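# Spectral gap and rectifiability of stationary measures for random walks by diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\nu$ be a stationary measure for a random walk by $C^2$-diffeomorphisms of a closed manifold, the driving measure having finite symmetric support. We prove that if the Markov operator has a spectral gap on $L^2(\nu)$, then for some integer $k$ the measure $\nu$ is carried by countably many $k$-dimensional submanifolds and is absolutely continuous with respect to their volume. No expansion, pinching, irreducibility or volume preservation is assumed, and the Lyapunov exponents are arbitrary. In particular, every ergodic invariant probability measure of a $C^2$-action of a Kazhdan group on a closed manifold has this form.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $d\ge1$. Let $\mu$ be a probability measure on $\mathrm{Diff}^2(M)$ whose support $\Sigma$ is finite and stable under inversion, and let $\Gamma$ be the group it generates. A probability measure $\nu$ is *stationary* if $\nu=\sum_g\mu(g)\,g_*\nu$. It has a *spectral gap* if the operator
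$$T_\mu f=\sum_g\mu(g)\,f\circ g$$
does not have $1$ in its spectrum on the functions of mean zero in $L^2(\nu)$.

We call $\nu$ *$k$-rectifiable* if it is absolutely continuous with respect to the Hausdorff measure $\mathcal H^k$ and, for every $\alpha<1$, is carried by countably many $k$-dimensional submanifolds of class $C^{1+\alpha}$. Such measures are the nonlinear counterpart of the homogeneous measures in the theorems of Ratner and Benoist–Quint. We show the following.

- (a) **Rectifiability.** A stationary measure with a spectral gap is $k$-rectifiable for some integer $k$.
- (b) **Rigidity for Kazhdan groups.** If $\Gamma$ has property (T), every ergodic $\Gamma$-invariant probability measure is $k$-rectifiable for some integer $k$.

Neither statement assumes anything about the derivatives of the maps. The tangent bundle may mix isometric and expanding directions, and may have invariant subbundles without invariant complement.

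*Related works.* Stationary measures of algebraic actions were classified by Bourgain–Furman–Lindenstrauss–Mozes [BFLM] and Benoist–Quint [BQ]. For diffeomorphisms, Brown–Rodriguez Hertz [BRH] treat surfaces. In any dimension, Brown–Eskin–Filip–Rodriguez Hertz [BEFRH] obtain absolute continuity for conservative uniformly expanding walks without zero exponents. Bénard–Zhang [BZ], whose paper is our starting point, allow zero exponents under gap and pinching conditions, and also prove equidistribution. Further criteria allowing zero exponents appear in [BEFRH2]. In the classification theorems for uniformly expanding walks, the hypotheses on the derivative rule out submanifolds of intermediate dimension. A spectral gap on a Sobolev space is the last ingredient of [BZ]. Here a gap on $L^2(\nu)$ is the only hypothesis.

For Kazhdan groups, Zimmer [Z2] proved that a volume-preserving action with a measurable invariant metric has discrete spectrum. See [T] for recent work on these groups in the Zimmer program. More is known for higher-rank lattices, where cocycle superrigidity is available, for instance in low dimension [BFH] and for real-analytic actions [RHW]. Statement (b) uses only property (T) and holds in every dimension.

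Like that of [BZ], our proof has three phases, though the tools are different. In Phase I, a monotonicity formula shows that $\nu$ looks like Lebesgue measure on a $k$-plane at all small scales. In Phase II, this flatness improves at a polynomial rate, which produces the submanifolds. In Phase III, an identity for the Hilbert transform excludes singular measures on them.

<p align="center">* * *</p>

### 1.1. Examples of application

**Theorem 1.1.** *Let a discrete group with property (T) act on $M$ by $C^2$-diffeomorphisms. Every ergodic invariant probability measure $\nu$ is $k$-rectifiable for some $k\in\{0,\dots,d\}$. In particular, $r^{-k}\nu(B(x,r))$ has a positive finite limit as $r\to0$ for $\nu$-almost every $x$.*

This applies, for example, to lattices in higher-rank simple Lie groups and in $\mathrm{Sp}(n,1)$, $n\ge2$, and to $\mathrm{SL}_n(\mathbb Z)\ltimes\mathbb Z^n$, $n\geq 3$. Intermediate values of $k$ occur, as the diagonal of $\mathbb T^3\times\mathbb T^3$ shows for $\mathrm{SL}_3(\mathbb Z)$.

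**Corollary 1.2.** *In the situation of Theorem 1.1, let $X$ be a Borel set meeting each $C^1$-submanifold of positive dimension in a null set of that submanifold, for instance a set with $\mathcal H^1(X)=0$. Every invariant probability measure carried by $X$ is carried by finite orbits.*

The next statement concerns arbitrary groups.

**Corollary 1.3.** *Let $\nu$ be stationary with a spectral gap. If $TM$ has no proper nonzero $\nu$-measurable invariant subbundle, then $\nu$ is finitely supported or absolutely continuous. If $\nu$ has Hausdorff dimension greater than $d-1$, then it is absolutely continuous.*

Thus, for walks with finite symmetric support close enough to the conservative regime, the atom-free stationary measure $\Upsilon_\mu$ of [BZ] can be singular only if $T_\mu$ has no gap on $L^2(\Upsilon_\mu)$.

### 1.2. Main results

**Theorem 1.4.** *Let $\mu$ be a probability measure on $\mathrm{Diff}^2(M)$ with finite symmetric support, and let $\nu$ be a stationary probability measure with a spectral gap. Then $\nu$ is $k$-rectifiable for some $k\in\{0,\dots,d\}$. Its tangent spaces form a $\Gamma$-invariant measurable subbundle of $TM$.*

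**Remark 1.5.** The gap cannot be dropped, as measures on horseshoes show. It is not necessary, as irrational rotations show. We do not prove that the submanifolds are closed, nor that the walk equidistributes from every point. Since our hypothesis bears on $\nu$, the theorem does not contain the results of [BZ].

### 1.3. Structure of the paper

Section 2 reduces Theorem 1.4 to three propositions. Section 3 collects consequences of the gap. Section 4 treats Phase I, Sections 5 and 6 treat Phase II, and Section 7 treats Phase III. The applications are derived in Section 8.

## 2. Notations and strategy

### 2.1. Notations and conventions

**Bundles.** A *bundle* is a measurable Euclidean vector bundle $E$ of finite rank over $(M,\nu)$, with a linear cocycle $\rho(g,x):E_x\to E_{gx}$ that is bounded for $g\in\Sigma$. It is *irreducible* if it has no proper nonzero invariant measurable subbundle, and *semisimple* if it is a direct sum of irreducible bundles. The invariant subbundles and quotients of a semisimple bundle are semisimple. They fall into finitely many measurable isomorphism classes.

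**Limits.** Limits in $n$ are taken along a fixed non-principal ultrafilter. We write $\Omega$ for the ultrapower of $(M,\nu)$ with its Loeb measure, and $x=\lim x_n$ for the point of $M$ below $\omega=(x_n)$. A tight sequence of measurable maps from $M$ to a Polish space has a limit defined on $\Omega$, and every measurable map on $\Omega$ is such a limit. By Lusin's theorem, a constant sequence $f$ has limit $f(x)$. A map on $\Omega$ is *standard* if it is almost surely a function of $x$.

**Implicit constants.** Constants in $\lesssim$ may depend on $M,\mu,\nu$. Other dependences are shown as subscripts.

### 2.2. Strategy of proof

**Setting 2.1.** Until Section 8, $\mu$ and $\nu$ are as in Theorem 1.4.

Define $J_g$ by $\nu(gA)=\int_AJ_g\,d\nu$. Stationarity reads $\sum_g\mu(g)J_{g^{-1}}=1$, so $J_g$ is bounded above and below for $g\in\Sigma$. The group $\Gamma$ acts on $\Omega$ with the same derivatives $J_g(x)$. The gap gives
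$$\mathrm{Var}_\nu(f)\lesssim\sum_{g\in\Sigma}\|f\circ g-f\|^2_{L^2(\nu)}.\tag{2.1}$$
In particular $\nu$ is ergodic. If $f$ has median $0$ and $R\ge1$, then (2.1) applied to $\min(1,f^\pm/R^2)$ yields
$$\nu(|f|>R^2)\lesssim R^{-2}+\sum_{g\in\Sigma}\nu(|f\circ g-f|>R).\tag{2.2}$$

We first choose metrics in which the derivative is almost semisimple. Take a maximal flag $E_1\subset\dots\subset E_l=TM$ of invariant subbundles. Let $\rho$ be the block diagonal part of $Dg$ for the splitting into the $E_i\cap E_{i-1}^\perp$. The bundle $(TM,\rho)$ is semisimple. Conjugating $Dg$ by the map equal to $n^i$ on the $i$-th block gives $\rho+O(1/n)$. Approximate this map closely, outside a set of measure $1/n$, by a smooth field of symmetric maps $1\le\delta_n\le n^d$. Then
$$\rho_n(g,x):=\delta_n(gx)\,Dg(x)\,\delta_n(x)^{-1}$$
tends to $\rho(g,x)$ in probability, and $\log\|\rho_n(g,\cdot)^{\pm1}\|$ is bounded in $L^2(\nu)$.

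At stage $n$, balls $B(x,r)$ and exponential maps refer to the metric $|\delta_n\cdot|$. We use the charts $\varphi_x=\delta_n(x)\circ\exp_x^{-1}$, with values in $T_xM$. Covering by balls of radius $r/2$ shows that, for $r\le R$ small in terms of $n$,
$$\int_{B(y,R)}\frac{d\nu(x)}{\nu(B(x,r))}\lesssim (R/r)^d,\qquad\text{hence}\qquad\int\frac{\nu(B(x,R))}{\nu(B(x,r))}\,d\nu(x)\lesssim (R/r)^d.\tag{2.3}$$
The *scenery* $\eta_{n,t}(x)$ is the image of $\nu$ under $e^t\varphi_x$, considered up to a positive factor.

**Phase I.**

**Proposition 2.2** (Flatness). *After passing to a subsequence of the metrics, there are an integer $k$ and times $T_n$ with the following property. For all $t_n\ge T_n$, the limit of $\eta_{n,t_n}$ is almost surely Lebesgue measure on $V_x$, for some $\rho$-invariant subbundle $V$ of rank $k$.*

We may increase $T_n$ at will. Any error that vanishes as $t\to\infty$ for fixed $n$ is therefore negligible.

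**Phase II.**

**Proposition 2.3** (Submanifolds). *There is a $\Gamma$-invariant subbundle $(\mathsf T_x)$ of $TM$ of rank $k$ with the following property. For every $\alpha<1$, a conull set is a countable union of Borel sets, each contained in a $C^{1+\alpha}$-submanifold tangent to $\mathsf T_x$ at the points of that set.*

**Phase III.**

**Proposition 2.4** (Absolute continuity). *We have $\nu\ll\mathcal H^k$.*

*Proof of Theorem 1.4.* Combine Propositions 2.3 and 2.4. ∎

## 3. Basic properties

### 3.1. Equivariant maps on the ultrapower

The next lemma is used in all three phases. Case (b) builds on the relation between strong ergodicity and hyperfinite quotients found by Jones–Schmidt [JS].

**Lemma 3.1.** *Let $B$ be a Lie group, $Y$ a standard Borel $B$-space, and $c:\Gamma\times M\to B$ a cocycle. Let $y:\Omega\to Y$ satisfy $y(g\omega)=c(g,x)y(\omega)$. Then $y$ is standard in each of the following cases:*

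- *(a) $Y$ is a real algebraic variety with an algebraic action of $B$, or the space of finite subsets of such a variety;*
- *(b) $B$ is compactly generated and has polynomial growth.*

*Proof.* Embed $Y$ in $[0,1]$ as a Borel set and write $y=\lim y_n$. Let $Q_x$ be the law of $(y\circ g)_{g\in\Gamma}$ given $x$. For $l\geq1$, the measure $\int\delta_x\otimes Q_x^{\otimes l}\,d\nu$ is the iterated limit, in $n_1,\dots,n_l$, of the laws of
$$\big(x,(y_{n_1}(gx))_g,\dots,(y_{n_l}(gx))_g\big).$$
Inequality (2.1) passes to this limit for continuous functions, hence for all functions in $L^2$. So the system formed by $l$ conditionally independent copies $y^1,\dots,y^l$ satisfies (2.1), and is ergodic.

We claim that $(y^1,\dots,y^l)$ lies almost surely in a single $B$-orbit. In case (a) the orbits are countably separated [Z1, §3.1], and ergodicity suffices.

In case (b), [JKL, Theorem 1.16] provides a Borel map $Y^l\to\{0,1\}^{\mathbb N}$ such that two points are in the same orbit exactly when their images eventually agree. The tail of the image beyond index $i$ is fixed by $\Sigma$ with probability tending to $1$ as $i\to\infty$. By (2.1), for large $i$ every event determined by this tail has probability close to $0$ or $1$. The law of the tail thus has an atom. One orbit therefore has positive measure, and it is conull by ergodicity.

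The stabilizer $B_l$ of $(y^1,\dots,y^l)$ is closed and has constant dimension. Choose $l$ with $\dim B_l=\dim B_{l+1}$. By the claim, given $x,y^1,\dots,y^l$, the point $y^{l+1}$ lies in a single $B_l$-orbit, and this orbit is countable. So the law of $y$ given $x$ is atomic. The invariant event $y^1=y^2$ then has positive probability, hence probability one. ∎

### 3.2. Conformal bundles

Call a bundle *conformal* if it is spanned by a finite equivariant family of subspaces with equivariant conformal structures. Its cocycle is then cohomologous to one with values in the stabilizer of such a family [Z1, Lemma 5.2.11]. Up to finite index, this stabilizer is a closed subgroup of a product of linear similarity groups. So Lemma 3.1(b) applies to it.

**Lemma 3.2.** *(i) Let $(\sigma_x)$ be an equivariant family of probability measures on $\mathbb P(E_x)$. Then $\sigma_x$ is a countable sum of mutually singular measures $\sigma_L$, carried by subspaces $L$. These form finite equivariant families and have equivariant conformal structures.*

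*(ii) An irreducible bundle with a single Lyapunov exponent is conformal.*

*Proof.* Part (i) is Furstenberg's argument [Fu], [Z1, §3.2]. Write $\sigma_x$ uniquely as $\sum_L\sigma_L$, where $\sigma_L$ is carried by $\mathbb P(L)$ and charges no smaller subspace. Only finitely many $\sigma_L$ have a given positive mass. The function $q\mapsto\int\log(q(\xi)/|\xi|^2)\,d\sigma_L$ is proper and strictly convex on inner products of determinant one. Its minimizer is the required conformal structure.

For (ii), Ledrappier's invariance principle [Le, AV] states that, when the extremal exponents coincide, any stationary lift of $\nu$ to $\mathbb P(E)$ has equivariant conditional measures. Apply (i). One finite family already spans $E$, by irreducibility. ∎

### 3.3. Harmonic metrics

Given a measurable metric $h$ on a bundle, define $h_x$-self-adjoint maps $A=A(g,x)$ by $\rho(g,x)^*h_{gx}=h_xe^{A}$. The *energy* of $h$ is $\sum_{g\in\Sigma}\int\mathrm{tr}(A^2)\,d\nu$. It is convex, because the space of inner products has nonpositive curvature. The following is a measurable version of Corlette's theorem [Co].

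**Lemma 3.3.** *A semisimple bundle has a metric $h$ of least energy. For every bounded field $X$ of $h$-self-adjoint maps,*
$$\sum_{g\in\Sigma}\int\mathrm{tr}\Big(A\big(\rho(g,x)^{-1}X(gx)\rho(g,x)-X(x)\big)\Big)\,d\nu=0.\tag{3.1}$$

*Proof.* Equation (3.1) is the first variation of the energy. It is preserved by orthogonal sums, and by convexity it characterizes minimizers. So we may assume that the bundle is irreducible.

Take a minimizing sequence, and consider the logarithms of its eigenvalues relative to the given metric. By (2.1) they have bounded variance. Suppose that the difference of the means of two consecutive ones diverges. The span of the lower eigenvectors then converges to an equivariant proper subspace over $\Omega$. It is standard by Lemma 3.1(a), which contradicts irreducibility.

After multiplication by constants, the sequence is therefore bounded in the Hadamard space of $L^2$-metrics. A continuous convex function attains its minimum on a closed ball of that space. ∎

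## 4. Flatness at small scales: Proof of Proposition 2.2

### 4.1. Limit sceneries

Let $\mathbf P_{n,t}$ be the law of $(x,\eta_{n,t}(x))$. As $t$ varies, it follows an orbit of the zooming flow. This flow is continuous on laws of measures whose support contains $0$.

By (2.3), the sets $\mathcal X_n$ of limit points as $t\to\infty$ lie in a common compact set. Pass to a subsequence for which $\mathcal X_n\to\mathcal X$ in the Hausdorff distance. Choose $T_n$ so that $\mathbf P_{n,t}$ is $1/n$-close to $\mathcal X_n$ for $t\ge T_n$. The set $\mathcal X$ is compact and flow-invariant. It consists of the laws of the limits $\eta=\lim\eta_{n,t_n}$ with $t_n\ge T_n$.

Each such $\eta$ has three properties. First, it is $\rho$-equivariant, by Taylor's formula and Lebesgue differentiation of $J_g$. Second, $\mathbb E[\eta(B_R)/\eta(B_r)]\lesssim(R/r)^d$ for $r\leq R$, so $\eta$ has polynomial growth. Third, writing $\eta-a$ for the translate by $-a$, we have the mass transport identity
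$$\mathbb E\int F(x,\eta,a)\,d\eta(a)=\mathbb E\int F(x,\eta-a,-a)\,d\eta(a)\tag{4.1}$$
for Borel functions $F\ge0$ homogeneous of degree $-1$ in $\eta$; compare [MP, Ho].

To prove (4.1), it suffices to treat $F$ continuous, supported in $|a|\le R$, and bounded by $1/\eta(B_{3R})$. Both inner integrals are then bounded and continuous, and (4.1) is the limit of Fubini's theorem for $\nu\otimes\nu$.

By (4.1), an almost sure property of $(x,\eta)$ also holds for $(x,\eta-a)$, for $\eta$-almost every $a$.

### 4.2. A monotonicity formula

Given an inner product $S$ on $T_xM$, put $\gamma_S(y)=e^{-|y|_S^2/2}$. Let $\eta_{S,y}$ be the probability measure proportional to $\gamma_S(a-y)\,d\eta(a)$, let $C_S(y)$ be its covariance, and set $G_S(y)=C_S(y)S$. In $S$-orthonormal coordinates,
$$G_S(y)=\mathrm{Id}+\mathrm{Hess}\log(\eta*\gamma_S)(y).\tag{4.2}$$
Let $Y$ be Gaussian with density proportional to $\gamma_S$. Write $G=G_S(Y)$ and $\bar G_x(S)=\mathbb E[G\mid x]$.

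**Lemma 4.1.** *We have $0\le\bar G_x(S)\le\mathrm{Id}$ and $\mathbb E[\|G\|^2\mid x]\lesssim1$. If $A$ is $S$-self-adjoint, then*
$$\frac{d}{ds}\Big|_{s=0}\bar G_x(Se^{sA})=\mathbb E[GA-GAG\mid x].$$

*Proof.* Apply (4.1) to
$$F(x,\eta,a)=\int\frac{\gamma_S(y)\gamma_S(y-a)}{\eta*\gamma_S(y)}\,f(x,\eta-y,a-y)\,dy,$$
where $f$ depends only on the class of the measure. This shows that, given $x$ and $\eta-Y$, the position $-Y$ of the origin has law $\eta_{S,Y}-Y$. So $C_S(Y)$ is a conditional covariance of $Y$, which gives both bounds.

For $S>S_0$, a Gaussian observation of precision $S$ is equivalent to one of precision $S_0$ together with an independent one of precision $S-S_0$. Conditioning on the first, we see that $C_S$ is the posterior covariance for a probability prior. The usual formula for Gaussian channels [PP], also familiar from stochastic localization [El], gives the derivative of $\mathbb E[C_S\mid x]$ in a direction $\dot S$ as $-\mathbb E[C_S\dot SC_S\mid x]$. Take $\dot S=SA$. ∎

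Let $h$ and $A=A(g,x)$ be given by Lemma 3.3 for $(TM,\rho)$. For $\mathbf P\in\mathcal X$ define
$$\Psi(\mathbf P)=\sum_{g\in\Sigma}\int_M\int_0^1\mathrm{tr}\big(A^2\,\bar G_x(he^{sA})\big)\,ds\,d\nu.$$
This function is continuous on $\mathcal X$, by the growth bound and Lemma 4.1.

**Lemma 4.2.** *The function $\Psi$ does not increase along the flow. If it is constant on the orbit of $\mathbf P$, then almost surely $G_h(y)$ commutes with $A(g,x)$ for all $y$ and all $g\in\Sigma$.*

*Proof.* Zooming for time $t/2$ amounts to multiplying the inner product by $e^t$. At $S=e^the^{sA}$, Lemma 4.1 gives
$$\partial_t\,\mathrm{tr}(A^2\bar G)-\partial_s\,\mathrm{tr}(A\bar G)=\mathbb E\big[\mathrm{tr}(AGAG-A^2G^2)\mid x\big]=-\tfrac12\,\mathbb E\big[\|[A,G]\|^2\mid x\big],$$
with the Hilbert–Schmidt norm of $S$. Integrate in $s$ and $x$, and sum over $g$. By equivariance,
$$\bar G_x(e^the^A)=\rho(g,x)^{-1}\bar G_{gx}(e^th)\rho(g,x).$$
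So the contribution of $\partial_s\,\mathrm{tr}(A\bar G)$ vanishes by (3.1). The last assertion follows from the continuity of $G_S(y)$ in $(S,y)$. ∎

### 4.3. The equality case

**Lemma 4.3.** *If $\Psi$ is constant on the orbit of $\mathbf P$, then $\eta$ is standard and is a Haar measure on a closed subgroup of $T_xM$.*

*Proof.* **Step 1: there is no Gaussian factor.** Consider the vector space
$$\mathcal N(\eta)=\{(v,\ell):\ v\in T_xM,\ \ell\text{ an affine function},\ \partial_v\eta=\ell\eta\}.$$
It is standard by Lemma 3.1(a). Hence $\mathcal N(\eta-a)=\mathcal N(\eta)$ for $\eta$-almost every $a$. If $(v,\ell)$ belongs to it, so does $(v,\ell(\cdot+a))$, which forces $\ell(a)=\ell(0)$. Thus $\ell$ is constant on the linear span $U$ of $\mathrm{supp}\,\eta$. Polynomial growth makes this constant zero.

It follows that $\mathcal N(\eta)=D\oplus U^\perp$, where $D$ is the largest subspace under which $\eta$ is translation-invariant. So $D$ and $U$ are standard, and $\eta$ descends to a measure $\eta'$ on $U/D$ with $\mathcal N(\eta')=0$.

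**Step 2: product decompositions.** Fix an inner product on $U/D$. By (4.2) and uniqueness of Laplace transforms, $\eta'$ is a product along an orthogonal splitting exactly when the corresponding projections commute with every $G(y)$.

Any two such projections $\pi,\pi'$ commute, as in the Kac–Bernstein theorem. Indeed, the third derivative $\tau$ of $\log(\eta'*\gamma)$ is a symmetric trilinear form in which both projections can be moved from one argument to another. Hence
$$\tau(\pi\pi'u,v,w)=\tau(u,\pi v,\pi'w)=\tau(\pi'\pi u,v,w).$$
For $v$ in the range of $[\pi,\pi']$, the function $\ell=\partial_v\log(\eta'*\gamma)$ is therefore affine. Undoing the convolution gives $\partial_{v+\nabla\ell}\,\eta'=\ell\eta'$, so $v=0$ by Step 1. Consequently $\eta'$ has a finest orthogonal product decomposition.

**Step 3: conclusion.** By Lemma 4.2, $\eta$ is a product over the eigenspaces of $A$. So $A$ preserves $D$ and $U$, and $\eta'$ is also such a product. The finest $h$-orthogonal decomposition of $\eta'$ thus refines these eigenspaces. It is then orthogonal for $he^A$, and the two metrics are proportional on each summand. It is therefore also the finest decomposition for $he^A$.

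This decomposition is thus equivariant, and $\rho$ is conformal on its summands. It is standard by Lemma 3.1(a), so $U/D$ is a conformal bundle. By Lemma 3.1(b), $\eta'$ is standard, and so is $\eta$.

By (4.1), $\eta-a$ is now proportional to $\eta$ for every $a$ in the support. The support is thus a closed subgroup, and $\eta$ is its Haar measure times a positive character. Polynomial growth makes the character trivial. ∎

### 4.4. Proof of Proposition 2.2

We use a standard argument from Conley's theory of chain recurrence.

**Lemma 4.4.** *Let $\psi$ be continuous on $\mathcal X$ and non-increasing along the flow. Suppose that it takes finitely many values on the union of the orbits where it is constant. Then $\psi$ is constant.*

*Proof.* Otherwise choose $[c-2\varepsilon,c+2\varepsilon]\subset(\min\psi,\max\psi)$ avoiding those values. The function $\psi$ is constant on the limit set of any orbit. So, by compactness, every orbit starting in $\{\psi\le c+2\varepsilon\}$ enters $\{\psi<c-2\varepsilon\}$ within a uniform time $R$.

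Extend $\psi$ continuously beyond $\mathcal X$. For $n$ large and $t\ge T_n$, the inequality $\psi(\mathbf P_{n,t})\le c$ implies $\psi(\mathbf P_{n,t+R})\le c$, and $\psi\le c+\varepsilon$ at the times in between. But $\mathcal X_n$ is close to $\mathcal X$, so $\psi(\mathbf P_{n,t})$ takes values below $c$ and above $c+\varepsilon$ at arbitrarily large times. This is a contradiction. ∎

We check that the lemma applies to $\Psi$. By Lemma 4.3, an orbit on which $\Psi$ is constant converges to Lebesgue measure on an invariant subbundle $D$. For this measure, $G$ is the orthogonal projection onto $D$, and it commutes with $A$. So the $h$-orthogonal complement of $D$ is invariant, and $\Psi$ equals the energy of $h|_D$. This is the least energy of $D$, which depends only on its isomorphism class.

Hence $\Psi$ is constant on $\mathcal X$. By Lemma 4.3, every limit scenery is Haar measure on a standard closed subgroup $\Lambda_x$.

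Let $\lambda_1\le\dots\le\lambda_d$ in $[0,\infty]$ be the successive minima of $\Lambda_x$. They are continuous in the Chabauty topology [Kl], and convergence of Haar measures implies Chabauty convergence. The function $\mathbb E\sum_ie^{-\lambda_i}$ decreases strictly along the flow unless $\Lambda_x$ is almost surely a subspace. In that case it equals the dimension of the subspace, which is constant by ergodicity. A second application of Lemma 4.4 concludes the proof. ∎

## 5. Rigidity of equivariant graphs

In Phase II we magnify the distance between $\nu$ and a plane, and obtain a random graph. This section shows that the graph is flat.

Let $V,W$ be semisimple bundles, $p\in(0,1]$ and $\alpha\in[0,1)$. For a measurable map $u:V_x\to W_x$, set
$$\theta_j(z)=\inf_{\ell\text{ affine}}\Big(\frac1{|B(z,e^j)|}\int_{B(z,e^j)}|u-\ell|^p\Big)^{1/p},\qquad j\in\mathbb Z.$$

**Theorem 5.1.** *Let $\omega\mapsto u_\omega$ be an equivariant family of measurable maps $V_x\to W_x$, defined modulo affine maps. Assume that its law given $x$ is translation-invariant and that*
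$$\sup_j\ \mathbb E\big[\big(\log^+(e^{-(1+\alpha)j}\theta_j(0))\big)^2\big]<\infty.\tag{5.1}$$
*Then $u$ is almost surely affine.*

*Proof.* Write $\Delta_vu=u(\cdot+v)-u$. Let $\mathcal L_x(v,v')$ be the law, given $x$, of $\Delta_v\Delta_{v'}u(z)$, where $z$ has any absolutely continuous law. It does not depend on that law, and it is equivariant.

**Step 1: size of second differences.** The best affine approximations on two largely overlapping balls of comparable radii differ by $O_p$ of the sum of the corresponding numbers $\theta$. At almost every $z$ they converge to $u(z)$ as the radius tends to $0$. Chaining gives, for $|v|\le|v'|$ and almost every $z$,
$$|\Delta_v\Delta_{v'}u(z)|\lesssim_p\sum_{z'}\ \sum_{e^j\le20|v'|}\min(1,e^{-j}|v|)\,\theta_j(z'),$$
where $z'$ runs over $z,\ z+v,\ z+v',\ z+v+v'$.

Fix a small $\varepsilon>0$. By (5.1) and Chebyshev's inequality, the bounds $\theta_j(z')\le e^{(1+\alpha)j+\varepsilon(m+|j|)}$ hold for all $j$, outside an event of probability $O(\varepsilon^{-2}m^{-1})$. Suppose they hold and $|v|,|v'|=e^{O(m)}$. Then, for large $m$,
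$$|\Delta_v\Delta_{v'}u(z)|\le e^{O(\varepsilon m)}\min\big(|v||v'|^\alpha,\ |v|^\alpha|v'|\big).\tag{5.2}$$

**Step 2: exponents.** Consider the two-sided stationary walk through $x$. Its future has law $\mu^{\otimes\mathbb N}$. Its past moves from $x$ to $g^{-1}x$ with probability $\mu(g)J_{g^{-1}}(x)$. Past and future are independent given $x$.

Let $\chi_+$ and $\chi_-$ be the forward and backward growth rates of a vector. By Oseledets' theorem, $\chi_++\chi_-\ge0$ on nonzero vectors, with equality exactly on the Oseledets spaces.

Apply (5.2) at times $\pm m$. Its conditional probability of failure, given the position at that time, tends to $0$ almost surely along a subsequence. Let $v,v'$ lie in Oseledets spaces of exponents $\lambda,\lambda'$. We obtain, for $\mathcal L_x(v,v')$-almost every $w$,
$$\chi_+(w)\le\lambda+\alpha\lambda',\qquad\chi_-(w)\le-\lambda'-\alpha\lambda.$$
The two bounds add up to $(1-\alpha)(\lambda-\lambda')$. So $w=0$ if $\lambda<\lambda'$. If $\lambda=\lambda'$, then $w$ lies in the Oseledets space of exponent $(1+\alpha)\lambda$.

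**Step 3: independence of past and future.** Split $V$ into irreducible summands $V_i$, with extreme exponents $\lambda_i^-\le\lambda_i^+$. The bottom Oseledets space of $V_i$ depends only on the future. Its essential span, as the future varies, is invariant because $\Sigma$ is symmetric. This span is therefore $V_i$. Likewise, the top space depends only on the past and has essential span $V_i$.

The identity $\Delta_v\Delta_{v'}u=0$ is stable under sums in each of $v$ and $v'$. By Step 2 and independence, it holds on $V_i\times V_j$ whenever $\lambda_i^-<\lambda_j^+$. By symmetry, it can fail only if $V_i$ and $V_j$ have one and the same exponent $\lambda$.

In that case, $\mathcal L_x(v,v')$ is carried by the Oseledets space of exponent $(1+\alpha)\lambda$ for almost every trajectory. Let $W_l$ be an irreducible summand of $W$ with at least two exponents. Suppose that $(1+\alpha)\lambda$ is below its top exponent. The vectors of $W_l$ with $\chi_+\le(1+\alpha)\lambda$ for almost every future form a proper invariant subbundle, which must be zero. Otherwise $(1+\alpha)\lambda$ is above the bottom exponent, and we argue with the past. In both cases, the second differences have no component in $W_l$.

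**Step 4: conclusion.** Let $V',W'$ be the sums of the summands with a single exponent. By Step 3, $u$ is, modulo affine maps, a map $V'\to W'$. These bundles are conformal by Lemma 3.2(ii), so the class of $u$ is standard by Lemma 3.1(b).

Its law given $x$ is a translation-invariant Dirac mass. Hence every $\Delta_vu$ is affine, and $u$ is a polynomial of degree at most two. Since $\alpha<1$, (5.1) with $j\to+\infty$ excludes a quadratic part. ∎

## 6. Improvement of flatness: Proof of Proposition 2.3

We argue by blow-up, as in De Giorgi's regularity theory. The exponent $p\in(0,1]$ will be fixed in §6.3 in terms of $M,\mu,\nu$.

### 6.1. Measuring flatness

Let $s_n$ be large in terms of $n$. For integers $s\ge s_n$, set
$$m_s(x)=\nu(B(x,e^{-s})),\qquad N_s(x)=\min_P\int_{B(x,e^{-s})}\big(\mathrm{dist}(\varphi_xy,P)+se^{-2s}\big)^p\,d\nu(y),$$
where $P$ ranges over affine $k$-planes. For $s<s_n$, set $m_s=N_s=1$. Both sequences are non-increasing. Define
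$$\hat m_t=\sum_{i\ge0}e^{-(d+3)i}m_{t-i},\qquad\hat N_t=\sum_{i\ge0}e^{-(d+3)i}N_{t-i},\qquad b_t=\hat N_t/\hat m_t.$$

Let $g\in\Sigma$ and $c=\lceil\log(2\max\|\rho_n(g,x)^{\pm1}\|)\rceil$. The term $se^{-2s}$ absorbs the Taylor remainder of $g$. So, for all $s$,
$$N_s(gx)\lesssim e^cN_{s-c}(x),\qquad m_s(gx)\lesssim m_{s-c}(x).$$
Hence $|\log b_t(gx)-\log b_t(x)|\lesssim c$. By (2.1) and (2.3), for $t\ge T_n$,
$$\mathrm{Var}_\nu(\log b_t)\lesssim1,\qquad\int\frac{\hat m_t}{m_t}\,d\nu\lesssim1,\qquad\int e^{pt}b_t\,d\nu\lesssim1.\tag{6.1}$$
Put
$$\ell_n(t)=pt+\int\log b_t\,d\nu,\qquad\alpha_n=-\limsup_{t\to\infty}\frac{\ell_n(t)}{pt}\in[0,1].$$

**Proposition 6.1.** *If $p$ is small enough, then $\lim\alpha_n=1$.*

We will compare planes as follows.

**Lemma 6.2.** *Let $\lambda$ be a probability measure on the unit ball of $\mathbb R^d$, with $\int\mathrm{dist}(\cdot,L)^p\,d\lambda\ge\kappa^p$ for every $(k-1)$-plane $L$. (Take $\kappa=1$ if $k=0$.) Let $P,P'$ be $k$-planes for which this integral is at most $\theta^p$, where $\theta\le1$. Then $P\cap B_2$ lies within distance $O_p(\theta/\kappa)$ of $P'$.*

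*Proof.* We may assume that $\theta/\kappa$ is small. Let $\delta$ be the maximum of $\mathrm{dist}(\cdot,P')$ on $P\cap B_2$. On $P$, this distance dominates the modulus of an affine function that reaches $\delta$ on $P\cap B_2$. That modulus is either at least $\delta/2$ on $P\cap B_2$, or at least $\frac\delta8\mathrm{dist}(\cdot,L)$ for a hyperplane $L$ of $P$. Integrate its $p$-th power against the projection of $\lambda$ to $P$. The result is at most $2\theta^p$. ∎

### 6.2. The blow-up

Suppose that $\alpha:=\lim\alpha_n<1$. The function $L(t)=\ell_n(t)+p\alpha_nt$ satisfies $\limsup L(t)/t=0$. Choose $T$ very large with $L(T)\ge-T/n^2$ and $L\le T/n^2$ on $[T/2,2T]$. Let $t=t_n$ maximize $L(t)-|t-T|/n$ on this interval. Then $|t-T|\le2T/n$, and for each fixed $j\in\mathbb Z$,
$$\ell_n(t-j)\le\ell_n(t)+p\alpha j+o(1).$$

Set $r=e^{-t}$ and $\beta=e^{\ell_n(t)/p}$. We have $\beta=r^{\alpha+o(1)}$, so Taylor remainders are $o(\beta r)$. Proposition 2.2 gives $e^{pt}b_t\to0$ in probability, so $\beta\to0$ by (6.1). Again by (6.1), the variables
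$$Z_j=\lim\frac{N_{t-j}}{m_{t-j}\,(\beta re^{(1+\alpha)j})^p}\qquad\text{satisfy}\qquad\sup_j\mathbb E\big[(\log^+Z_j)^2\big]\lesssim1.\tag{6.2}$$

We also need a lower bound. We have $\hat N_t\le2N_{t-j}+e^{-(d+3)j}\hat N_{t-j}$ for $j\ge0$. The ratio $e^{-(d+2)j}\hat N_{t-j}/\hat N_t$ is tight, uniformly in $j$, by (2.3), (6.1) and the choice of $t$. Since $\hat N_t\ge b_tm_t$, we conclude that
$$\text{almost surely, }Z_j>0\text{ for some }j.\tag{6.3}$$

We record a consequence of flatness. Choose $x$ with law $\nu$, then $y$ with the normalized law $\nu|_{B(x,Rr)}$. The density of $y$ is $\int_{B(y,Rr)}\nu(B(x,Rr))^{-1}d\nu(x)$. By Proposition 2.2 it tends to $1$ in probability, hence in $L^1$.

Now consider a limit object built at scale $r$ whose value at $y$ is the corresponding translate of its value at $x$. Its law given $x$ is invariant under convolution with the uniform measure on the ball of radius $R$ in $V_x$. Letting $R\to\infty$ shows that
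$$\text{this law is invariant under translations by }V_x.\tag{6.4}$$

**Lemma 6.3.** *There are $k$-planes $P(x)$ such that, for every $R$, we have $\mathrm{dist}(\varphi_xy,P(x))/(\beta r)\to0$ in probability, with $x,y$ chosen as above.*

*Proof.* Let $P_j(x)$ realize $N_{t-j}(x)$. Apply Lemma 6.2, using Proposition 2.2 and (6.2). On balls of radius $O(r)$, the following planes lie within a tight multiple of $\beta r$ of $P_0(x)$: the planes $P_j(x)$, the planes $P_0(y)$, and the pull-backs of $P_0(gx)$. The direction of $P_0(x)$ tends to $V_x$.

Rescale by $1/r$ along $P_0(x)$ and by $1/(\beta r)$ across it. The measure $\nu/m_t$ converges to a measure on $V_x\oplus W_x$, where $W=TM/V$. No mass escapes, so its projection to $V_x$ is Lebesgue. Consider its class modulo the maps $(v,w)\mapsto(v,w+\ell(v))$ with $\ell$ affine. By the previous paragraph, (6.4) applies to this class.

By (6.2) and Fatou's lemma, over the ball $B(0,e^j)$ the mean of $|w-\ell_j(v)|^p$ is at most $Z_je^{(1+\alpha)pj}$, for some affine $\ell_j$. Let $s(v)$ be the mean of $\min(1,|w-w'|)$ over independent points $w,w'$ of the fibre above $v$. The average of $s$ on $B(0,e^j)$ tends to $0$ in probability as $j\to-\infty$. By (6.4), its expectation does not depend on $j$. So $s=0$, and the limit measure is carried by the graph of a map $u$.

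The class of $u$ modulo affine maps is equivariant for the cocycles induced by $\rho$ on $V$ and $W$, and it satisfies (5.1). By Theorem 5.1, $u$ is affine. Take planes $P(x)$ whose rescalings converge to its graph. ∎

### 6.3. Proof of Proposition 6.1

Lemma 6.3 does not yet contradict (6.3). The integral defining $N_{t-j}$ could come from a small mass far from the plane. We show that this mass yields an almost invariant probability density concentrated on a small set.

**Step 1: a weight.** By Lemmas 6.2 and 6.3, there are $\varepsilon_n\to0$, $R_n\to\infty$ and sets of *regular* points, of measure tending to $1$, with the following properties. The planes of two regular points at distance at most $R_nr$ agree up to $\varepsilon_n\beta r$ at that scale. The same holds for $gP(x)$ and $P(gx)$ when $x$ and $gx$ are regular. Finally, $\rho_n(g,x)^{\pm1}$ is uniformly bounded at regular points.

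Define
$$\Theta(y)=\Big(\varepsilon_n+\frac{\mathrm{dist}(\varphi_xy,P(x))}{\beta r}\Big)^p,$$
where $x$ is a regular point within $R_nr/4$ of $y$. Put $\Theta(y)=0$ if there is none. Then $\Theta\to0$ in probability. For each $R$, and for $x$ outside a set of measure $o(1)$,
$$|\log\Theta(gy)-\log\Theta(y)|\lesssim p\qquad\text{for all }y\in B(x,Rr),\ g\in\Sigma.\tag{6.5}$$

Let $\xi$ be the limit of the images of $\Theta\nu/m_t(x)$ under $\varphi_x/r$. It is nonzero by (6.3), and it satisfies (6.4). Comparing $P$ with $P_j$ gives
$$\xi(B_{e^j})\lesssim_pe^{(k+2p)j}Z_j\qquad(j\ge0).\tag{6.6}$$

**Step 2: a scale where the weight is equidistributed.** Let $\delta>0$. We claim that, if $p\le\delta$ is small enough in terms of $\delta$ and $d$, there are $R,a_*>0$ with the following property. With probability at least $1-\delta$, the measure $\xi$ viewed at scale $R$ is a constant $a\ge a_*$ times a measure that is $\delta$-close to Lebesgue measure on $V_x$. Closeness refers to the bounded Lipschitz distance on $B_{1/\delta}$.

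For a cube $Q\subset V_x$ of side $2^j$, put $a(Q)=\xi(Q\times B^{V^\perp}_{2^j})/|Q|$. By (6.4), the ergodic theorem and $\xi\neq0$, we have $\liminf_ja(Q)>0$ almost surely for centred cubes. So we may choose $a_*>0$ such that $a(Q)/a_*$ is as large as we wish, with high probability, for all large $j$.

Let $I_j=\mathbb E\log(a(Q)+a_*)$. By (6.2) and (6.6), $I_j\le2pj+O_{p,a_*}(1)$. Given $m$, there are thus arbitrarily large $j$ with $I_{j+m}-I_j\le3pm$.

Let $Q$ have side $2^{j+m}$, let $Q'$ be a uniformly chosen dyadic subcube of side $2^j$, and set $X=(a(Q')+a_*)/(a(Q)+a_*)$. Then $\mathbb EX\le1$ and $\mathbb E\log X\ge-3pm$, so
$$\mathbb E(X-1-\log X)\le3pm.$$
If $p$ is small in terms of $m$, then with high probability every ratio $a(Q')/a(Q)$ is close to $1$. Taking $m$ large proves the claim.

**Step 3: local averages are almost invariant.** Write $B(x)=B(x,Rr)$, and let $a(x)$ be the $\nu$-average of $\Theta$ on $B(x)$. By Step 2 there is a set $\mathcal G$, of measure at least $1-2\delta$, whose points $x$ satisfy the following: (6.5) holds near $x$, the measure $\nu$ is asymptotically flat there, $a(x)\ge a_*/2$, and $\Theta\nu/a(x)$ is $O(\delta)$-close to $\nu$ at scale $Rr$.

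The symbol $\approx$ means that a ratio tends to $1$ when $n\to\infty$ and then $\delta\to0$. By stationarity,
$$\int_{B(x)}\Theta\,d\nu=\sum_g\mu(g)\int_{g^{-1}B(x)}\Theta\circ g\,d\nu.$$
Together with (6.5), this gives, with probability $\approx1$,
$$a(x)\approx\sum_g\mu(g)J_{g^{-1}}(x)\,a(g^{-1}x).\tag{6.7}$$
The coefficients are bounded below and sum to $1$. So $\log a(gx)-\log a(x)$ is bounded with probability $\approx1$. If $\bar a$ is a median of $a$, then (2.2) shows that $\log(a/\bar a)$ is tight as $\delta\to0$.

Apply the bounded, strictly concave function $s\mapsto s/(s+\bar a)$ to (6.7). The backward walk preserves $\nu$, so the expected defect in Jensen's inequality tends to $0$. Therefore $a(gx)\approx a(x)$ in probability.

**Step 4: contradiction.** Define
$$F(y)=\Theta(y)\int_{\mathcal G\cap B(y)}\frac{d\nu(x)}{a(x)\,\nu(B(x))}.$$
Thus $F\nu$ is the distribution of $y$ when $x$ is chosen by $\nu|_{\mathcal G}$ and $y$ by the normalization of $\Theta\nu|_{B(x)}$. In particular $\int F\,d\nu\approx1$. The second factor has integral at most $2/a_*$, so $F\to0$ in probability as $n\to\infty$. Hence $\mathrm{Var}_\nu(\sqrt F)\approx1$.

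Fix a large constant $C$. With probability $\approx1$, the point $x$ and its neighbours $gx$ lie in $\mathcal G$. By (2.3), we may also assume that $\mathcal G$ has relative measure $\approx1$ in the balls of radius $CRr$ around them. The points $x'\in\mathcal G$ of the ball around $x$ satisfy $a(x')\approx a(x)$.

Therefore $F(y)\approx\Theta(y)/a(x)$ for all $y\in B(x,CRr/2)$ within $C\sqrt\delta\,Rr$ of $P(x)$. The same holds at $gx$. Both estimates apply to $y$ and $gy$ for a proportion $\approx1$ of $\Theta\nu|_{B(x)}$. By (6.5) and Step 3, $F(gy)\approx F(y)$ outside a set of small $F\nu$-measure.

This holds for both $g$ and $g^{-1}$, and $J_g$ is bounded. Hence
$$\|\sqrt F\circ g-\sqrt F\|_2^2\le\|F\circ g-F\|_1\to0.$$
The estimates of Steps 3 and 4 are uniform in $p\le\delta$. They contradict (2.1) once $\delta$ is small in terms of $M,\mu,\nu$. This fixes $\delta$, then $p$, and proves Proposition 6.1. ∎

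### 6.4. Proof of Proposition 2.3

Let $\alpha<1$. Fix $n$ such that $\alpha_n>\alpha$ and all $\mathbf P_{n,t}$ with $t\ge T_n$ are close to flat laws. By (2.3), (6.1) and the Borel–Cantelli lemma, for almost every $x$ and large $t$,
$$m_{t-i}\le t^2e^{(d+1)i}m_t\quad(i\ge0),\qquad N_t/m_t\le e^{-p(1+\alpha_n)t+o(t)}.\tag{6.8}$$

If $k\ge1$, define $N'_t$ and $b'_t$ using $(k-1)$-planes. By flatness, the median of $e^{pt}b'_t$ is bounded below. The variance bound in (6.1) holds for $b'_t$ too, so $b_t'\ge e^{-pt-o(t)}$ almost everywhere.

By (6.8), the terms with $i\ge\varepsilon t$ contribute at most $e^{-pt-\varepsilon t+o(t)}$ to $\hat N'_t/m_t$. Hence $N'_{t-\lceil\varepsilon t\rceil}\ge e^{-pt-o(t)}m_t$. Using (6.8) again and letting $\varepsilon\to0$, we get
$$N'_t/m_t\ge e^{-pt-o(t)}.\tag{6.9}$$

By Lemma 6.2, the optimal planes at times $t$ and $t+1$ are within $e^{-(1+\alpha_n)t+o(t)}$ of each other on the ball of radius $e^{-t}$. They converge at this rate to a linear subspace, which we write $\delta_n(x)\mathsf T_x$. The lemma also shows that no other plane approximates $\nu$ at such a rate. Hence $Dg(x)\mathsf T_x=\mathsf T_{gx}$.

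Split a conull set into countably many pieces on which (6.8) and (6.9) are uniform and $\mathsf T_x$ is almost constant. Let $x,y$ be points of one piece at a small distance $r$. Then
$$B(y,r)\subset B(x,2r)\subset B(y,3r).$$
Lemma 6.2 on $B(y,r)$ gives, in local coordinates,
$$\mathrm{dist}(\mathsf T_x,\mathsf T_y)\le r^\alpha,\qquad\mathrm{dist}(y-x,\mathsf T_x)\le r^{1+\alpha}.$$
By Whitney's extension theorem, the piece is locally contained in a $C^{1+\alpha}$-graph with these tangent spaces. ∎

## 7. From submanifolds to absolute continuity: Proof of Proposition 2.4

The case $k=0$ is trivial, so let $k\ge1$. By ergodicity, $\nu$ is either absolutely continuous or singular with respect to $\mathcal H^k$. We assume that it is singular.

### 7.1. An almost invariant half-density

At density points, sceneries concentrate on the tangent space. So $\delta_n(x)\mathsf T_x\to V_x$ in probability. Identify $V_x$ with $\mathbb R^k$ by a measurable isometry.

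For each $n$, choose finitely many disjoint compact pieces as in Proposition 2.3, with $\alpha=1/2$ and total measure at least $1-1/n$. Take them small enough to be sent to disjoint parts of $\mathbb R^k$ by charts whose differentials are $\delta_n(x)|_{\mathsf T_x}$ followed by maps converging to this identification. Let $\nu_n$ be the image of $\nu$. It is a singular measure on $\mathbb R^k$. We identify points with their images.

Outside a set of measure $o(1)$, each $g\in\Sigma$ agrees with a $C^{3/2}$-diffeomorphism $g_n$ between open subsets of $\mathbb R^k$. Moreover $Dg_n\to\rho|_V$ in probability.

The radius $r=r_n$ is chosen last, as small as needed. Let $\phi_r$ be the uniform probability density on $B_r$, and set
$$f=\nu_n*\phi_r,\qquad w=\sqrt f.$$
By Proposition 2.2, for $x$ of law $\nu$, we have in probability
$$\frac{f(x+rz)}{f(x)}\to1\ \text{ locally uniformly in }z,\qquad\frac{f(g_nx)\,|\det Dg_n(x)|}{f(x)}\to J_g(x).\tag{7.1}$$
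Up to $o(1)$, the measure $f\,dy$ is the law of $x+rz$ with $z$ uniform in $B_1$. So Scheffé's lemma gives
$$\|w(\cdot+rz)-w\|_2\to0,\qquad\big\||\det Dg_n|^{1/2}\,w\circ g_n-J_g^{1/2}w\big\|_2\to0.\tag{7.2}$$
Here and below, a bounded function on $M$ is represented on $\mathbb R^k$ by continuous functions converging to it in measure. These are chosen before $r_n$.

Let $c_n$ be a $\nu$-median of $f$. By (7.1) and (2.2), $\log(f/c_n)$ is tight. Its limit is equivariant for a real cocycle over $M$. By Lemma 3.1,
$$f/c_n\to f_\infty\ \text{ in probability, for some measurable }f_\infty:M\to(0,\infty).\tag{7.3}$$

### 7.2. Singular integrals of the half-density

For a symbol $a(y,\zeta)$, continuous in $y$ and smooth in $\zeta\in\mathbb S^{k-1}$, let $\mathrm{Op}(a)$ be the associated singular integral operator. Its norm is bounded in terms of finitely many $\zeta$-derivatives of $a$.

We use the classical calculus [Se, Ta, Ge]. Modulo locally compact operators, $\mathrm{Op}$ respects products and adjoints, and a $C^{3/2}$ change of variables acts on symbols by the cotangent map. Also, a sequence tending weakly to $0$ in $L^2$ has a subsequence with a *defect measure*: a positive measure whose integral against $a$ is the limit of $\langle\mathrm{Op}(a)w,w\rangle$.

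For fixed $n$, singularity of $\nu_n$ implies that $w\to0$ weakly as $r\to0$. Compact errors are therefore negligible. Choose $r_n$ far along a subsequence with a defect measure.

We apply this to a countable $\Gamma$-invariant algebra of symbols on $M\times\mathbb S^{k-1}$. We take it to contain the products of polynomials in $\zeta$, with rational coefficients, and indicators of a generating algebra of $M$. Put $w_a=\mathrm{Op}(a)w$. In the limit we obtain a probability measure $\sigma=\int\sigma_x\,d\nu(x)$ with
$$\lim\,\langle w_a,w_b\rangle=\int a\bar b\,d\sigma.\tag{7.4}$$
Each $\sigma_x$ is even, since $w$ is real. By (7.2) and change of variables, the family $(\sigma_x)$ is equivariant for the cotangent action of $\rho|_V$.

**Lemma 7.1.** *If $a$ is odd in $\zeta$, then $w_a/w\to0$ in measure for $f\,dy$.*

*Proof.* By (7.2), $\|w_a(\cdot+rz)-w_a\|_2\to0$. So, for $z$ uniform in any ball, $(w_a/w)(x+rz)$ is asymptotically equal to $(w_a*\phi_r)(x)/w(x)$. This last expression depends on $x$ alone, and its limit is a function $F_a$ on $\Omega$.

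By (7.4), $a\mapsto F_a$ extends to a contraction $L^2(\sigma)\to L^2(\Omega)$ with
$$\mathbb E\,F_a=\int a\,d\sigma.$$
It commutes with multiplication by $L^\infty(M)$. By (7.2), it commutes with $\Gamma$.

Apply Lemma 3.2(i) to $\sigma_x$. On each subspace $L$, the polynomials of bounded degree in $\zeta/|\zeta|_L$ form a space that depends only on the conformal structure. So $L^2(\sigma_x)$ is spanned by equivariant subspaces of finite dimension.

Let $a_1,\dots,a_l$ be a measurable orthonormal basis of one of them. The vector $(F_{a_i})_i$ is equivariant for an orthogonal cocycle over $M$, hence standard by Lemma 3.1. Thus every $F_a$ is standard, and
$$F_a=\mathbb E[F_a\mid x]=\int a\,d\sigma_x.$$
This vanishes when $a$ is odd. ∎

### 7.3. Proof of Proposition 2.4

Choose a direction $e$ with $\sigma(\zeta\cdot e=0)=0$. Let $H$ be the Hilbert transform in that direction, with multiplier $-i\,\mathrm{sgn}(\zeta\cdot e)$. Approximate this multiplier in $L^2(\sigma)$ by smooth odd ones, and use Plancherel's theorem and (7.4). Lemma 7.1 then shows that $Hw/w\to0$ in measure for $f\,dy$.

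After rescaling $c_n$, the set $A=\{1\le f_\infty\le2\}$ has positive measure. Let $0\leq\chi\leq1$ represent its indicator. Put
$$Z=\{\chi\ge1/2,\ c_n/2\le f\le4c_n\},\qquad v=w\,1_Z.$$
By (7.1) and (7.3), $\|v-\chi w\|_2\to0$ and $\|v\|_2^2\to\nu(A)$. By the calculus, $\|Hv-\chi Hw\|_2\to0$. Hence $c_n^{-1/2}Hv\to0$ in measure on $Z$, for the measure $c_n\,dy$.

Since $H$ is bounded on $L^4$, the function $c_n^{-1/2}Hv$ is bounded in $L^4(c_n\,dy)$. Uniform integrability gives
$$\int_Z(Hv)^2\,dy\to0.$$

On almost every line of direction $e$, the function $(v+iHv)^3$ lies in the Hardy space $H^1$ and so has integral zero. Taking real parts gives the classical identity
$$\int v^3\,dy=3\int v\,(Hv)^2\,dy.$$
The left side is at least $\sqrt{c_n/2}\,(\nu(A)+o(1))$. The right side is $o(\sqrt{c_n})$. This contradiction shows that $\nu\ll\mathcal H^k$. ∎

## 8. Proofs of the applications

*Proof of Theorem 1.1.* A discrete Kazhdan group is finitely generated. Let $\mu$ be uniform on a finite symmetric generating set of its image in $\mathrm{Diff}^2(M)$. By ergodicity, the unitary representation on functions of mean zero in $L^2(\nu)$ has no nonzero invariant vector. Property (T) then gives the spectral gap, and Theorem 1.4 applies. The last assertion follows from the differentiation theorem for measures. ∎

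*Proof of Corollary 1.2.* Almost every ergodic component is carried by $X$, and is $k$-rectifiable by Theorem 1.1. The assumption on $X$ forces $k=0$. An atomic ergodic invariant probability measure is uniform on a finite orbit. ∎

*Proof of Corollary 1.3.* The tangent spaces in Theorem 1.4 form an invariant subbundle of rank $k$, and $\nu$ has dimension $k$. The first assumption gives $k\in\{0,d\}$, and the second gives $k=d$. If $k=d$, then $\nu$ is absolutely continuous. If $k=0$, stationarity shows that the atoms of maximal mass form a finite invariant set, which is conull by ergodicity. ∎

## References

[AV] A. Avila, M. Viana, *Extremal Lyapunov exponents: an invariance principle and applications*, Invent. Math. 181 (2010).

[BZ] T. Bénard, Z. Zhang, *Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime*, arXiv:2605.27008.

[BQ] Y. Benoist, J.-F. Quint, *Stationary measures and invariant subsets of homogeneous spaces (II)*, J. Amer. Math. Soc. 26 (2013).

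[BFLM] J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, *Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus*, J. Amer. Math. Soc. 24 (2011).

[BEFRH] A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, *Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method*, preprint (2025).

[BEFRH2] A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, *Absolute continuity of invariant measures for random diffeomorphisms*, arXiv:2610.22654.

[BFH] A. Brown, D. Fisher, S. Hurtado, *Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)*, Ann. of Math. 196 (2022).

[BRH] A. Brown, F. Rodriguez Hertz, *Measure rigidity for random dynamics on surfaces and related skew products*, J. Amer. Math. Soc. 30 (2017).

[Co] K. Corlette, *Flat G-bundles with canonical metrics*, J. Differential Geom. 28 (1988).

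[El] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).

[Fu] H. Furstenberg, *Noncommuting random products*, Trans. Amer. Math. Soc. 108 (1963).

[Ge] P. Gérard, *Microlocal defect measures*, Comm. Partial Differential Equations 16 (1991).

[Ho] M. Hochman, *Dynamics on fractals and fractal distributions*, arXiv:1008.3731.

[JKL] S. Jackson, A. Kechris, A. Louveau, *Countable Borel equivalence relations*, J. Math. Log. 2 (2002).

[JS] V. Jones, K. Schmidt, *Asymptotically invariant sequences and approximate finiteness*, Amer. J. Math. 109 (1987).

[Kl] B. Kloeckner, *The space of closed subgroups of $\mathbb R^n$ is stratified and simply connected*, J. Topol. 2 (2009).

[Le] F. Ledrappier, *Positivity of the exponent for stationary sequences of matrices*, Lecture Notes in Math. 1186 (1986).

[MP] P. Mörters, D. Preiss, *Tangent measure distributions of fractal measures*, Math. Ann. 312 (1998).

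[PP] M. Payaró, D. Palomar, *Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels*, IEEE Trans. Inform. Theory 55 (2009).

[RHW] F. Rodriguez Hertz, Z. Wang, *Real-analytic actions of higher-rank lattices preserving an ergodic volume*, arXiv:2611.27557.

[Se] R. Seeley, *Singular integrals on compact manifolds*, Amer. J. Math. 81 (1959).

[T] *Groups with Property (T) and the Zimmer program*, arXiv:2612.17293.

[Ta] L. Tartar, *H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations*, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

[Z1] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.

[Z2] R. Zimmer, *Spectrum, entropy, and geometric data for smooth actions of Kazhdan groups*, Israel J. Math. 75 (1991).
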